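# An asymptotic Erdős–Sós theorem for linear hypergraphs and rainbow trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every properly edge-coloured linear $r$-uniform hypergraph of average degree $(1+o(1))k$ contains a rainbow copy of every $k$-edge hypertree of maximum degree $o(k)$. No assumption is made on the number of vertices. For paths, average degree $k+k^{1-c}$ suffices. This proves the Győri–Salia conjecture on linear paths in asymptotic form, in every uniformity. It also determines the rainbow Turán number of long paths asymptotically.

## 1. Introduction

An $r$-graph is *linear* if any two edges share at most one vertex. A *tree* is obtained from one edge by repeatedly adding an edge that contains exactly one old vertex. Let $P_k$ be the linear path with $k$ edges. The linear Turán number $\mathrm{ex}_L(n,T)$ is the maximum number of edges in a $T$-free linear $r$-graph on $n$ vertices.

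For $r=3$, Gyárfás, Ruszinkó and Sárközy [5] proved $\mathrm{ex}_L(n,P_k)\le 1.5kn$, and the bound $(2k-3)n$ for all trees with $k\ge2$ edges. Zhou and Yuan [17] proved $\mathrm{ex}_L(n,P_k)\le(2r-3)kn/2$ for general $r$. Győri and Salia [6] conjectured that for $r=3$,
$$\mathrm{ex}_L(n,P_k)\le (k/3+O(1))\,n .$$
Sharp bounds are known for $k\le4$ [5, 1, 13], and Tang, Wu and Zhang [15] settled the case $r=3$, $k=5$.

An edge-colouring is *proper* if intersecting edges have different colours. A subgraph is *rainbow* if all its edges have different colours. The rainbow Turán number $\mathrm{ex}^*(n,T)$ of Keevash, Mubayi, Sudakov and Verstraëte [9] is the maximum number of edges in a properly coloured $n$-vertex graph with no rainbow $T$. Ergemlidze, Győri and Methuku [4] proved $\mathrm{ex}^*(n,P_k)\le(9k/7+O(1))n$.

To my knowledge these are the best general bounds for large $k$. Asymptotically sharp results were known for special hosts, including trees in Steiner triple systems [7], rainbow trees and paths in complete graphs [10, 2], and rainbow paths in regular graphs [3]. We treat arbitrary hosts.

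**Theorem 1.** *For every $r\ge2$ and $\varepsilon>0$ there is $\delta>0$ such that the following holds. Let $T$ be an $r$-uniform tree with $k$ edges and maximum degree at most $\delta k$. Then every properly edge-coloured linear $r$-graph of average degree at least $(1+\varepsilon)k$ contains a rainbow copy of $T$.*

**Theorem 2.** *For every $r\ge2$ there is $c_r>0$ such that, for large $k$, every properly edge-coloured linear $r$-graph of average degree at least $k+k^{1-c_r}$ contains a rainbow $P_k$.*

Giving every edge its own colour yields the uncoloured statements. Thus, for all $n$ and $k$,
$$\mathrm{ex}_L(n,P_k)\le\Big(\frac kr+O(k^{1-c_r})\Big)n,\qquad \mathrm{ex}^*(n,P_k)\le\Big(\frac k2+O(k^{1-c_2})\Big)n .$$

The leading constants are optimal for every tree. By Wilson's theorem [16], a Steiner system $S(2,r,t)$ exists for all large $t\equiv1\pmod{r(r-1)}$. Take the largest such $t\le(r-1)k$. Disjoint copies of this system have degree $k-O(1)$ and contain no $k$-edge tree. Hence
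$$\mathrm{ex}_L(n,T)=(1+o(1))\,kn/r\qquad\text{whenever }\Delta(T)=o(k)\text{ and }k=o(n),$$
and the same holds for $\mathrm{ex}^*$ with $r=2$. We do not obtain the constant additive term in the Győri–Salia conjecture.

The degree condition in Theorem 1 cannot be dropped in general.

**Proposition 3.** *For every $r\ge4$ there are $\varepsilon>0$ and arbitrarily large $k$ such that some linear $r$-graph of average degree at least $(1+\varepsilon)k$ omits some $k$-edge tree.*

**Method.** We carry a binomial random set of unused vertices and colours, independent of our current position in the host. We show that a short random path can be taken out of this set so that the remainder still contains a binomial random set. The density drops by roughly the largest probability that the path uses a given element. Since the binomial distribution is restored exactly, no union bound over the host is needed.

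Moving a root through a random set is inspired by GPT-6 Astra's proof of the Erdős–Sós conjecture (see [14]). Planting and resampling are used in the spirit of [11].

## 2. Walks

Fix $r$, put $a=1/(100r^2)$, and let $k$ be large. All estimates are uniform in the host. A quantity is *negligible* if it is at most $\exp(-k^{\Omega(1)})$. "With overwhelming probability" (w.o.p.) and "almost every" allow an exceptional set of negligible measure. We often use the following consequence of Markov's inequality: if an event has negligible probability, then w.o.p. so does its conditional probability given another random variable.

Let $H$ be a properly coloured linear $r$-graph without isolated vertices. Let $U$ be the disjoint union of its vertex set and its colour set. For an edge $e$, let $\bar e\subseteq U$ consist of its vertices and its colour. Then *any two elements of $U$ lie in at most one set $\bar e$.*

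An *arc* is an edge with an ordering of its vertices. A *step at $u$* is an arc $e$ with first vertex $u$. Its *support* is the $r$-set $\bar e-u$. Different edges at $u$ give disjoint supports.

A *rooted tree* has a root edge. Every other edge $f$ has an *attachment vertex*, its vertex nearest the root, and a *parent*, the edge nearest the root containing that vertex. A *leaf* is an edge without children. We write $T_f$ for $f$ together with its descendants, and $|T|$ for the number of edges of $T$. A *planted tree* has a root vertex of degree one, which serves as the attachment vertex of the root edge. We regard $T_f$ as planted at the attachment vertex of $f$, and $P_h$ as planted at an end.

The *walk* of a planted tree $B$ from $u$ maps the root vertex to $u$. It then maps each edge, parents first, to a uniformly random step at the image of its attachment vertex. The *support* of an outcome is the union of the supports of its steps. An outcome is a *copy* if it is injective and rainbow.

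The *stationary walk* of a rooted tree starts instead from a uniformly random arc. Every edge is then mapped to a uniform arc, and every vertex has law $\pi(v)\propto d(v)$. An outcome $\phi$ has probability proportional to $\prod_t d(\phi(t))^{1-\deg t}$, so the law does not depend on the choice of root.

Let $w_B(u)$ be the expected sum of $1/d(v)$ over the steps of the walk of $B$ from $u$, where $v$ is the vertex at which the step is taken. If $H$ has average degree $d$, then for every $x\in U$,
$$\mathbb P(\text{the support contains }x)\le w_B(u),\qquad \mathbb E_\pi w_B=|B|/d. \tag{1}$$

**Lemma 4.** *Suppose $H$ has average degree $d$ and no subhypergraph has larger average degree. Then $H$ has minimum degree at least $d/r$. Moreover, if $c>0$ is fixed, $\zeta=k^{-c}$ and $h=\lceil k^{3c}\rceil$, then $\pi$-almost every $u$ satisfies*
$$w_{P_h}(u)\le(1+2\zeta)h/d. \tag{2}$$

*Proof.* Any $t$ edges cover at least $rt/d$ vertices. By the fractional Hall theorem there are weights $z(e,v)\ge0$, for $v\in e$, with sum $1$ on each edge and sum at most $d/r$ at each vertex. By counting, every vertex sum equals $d/r$. In particular $g(v):=d/(r\,d(v))\le1$.

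Let $v_0,e_1,v_1,\dots,e_h,v_h$ be the stationary walk of $P_h$. Given the walk up to $v_{i-1}$, the weight $z(e_i,v_i)$ has mean $(1-g(v_{i-1}))/(r-1)$. Given the walk from $v_i$ onwards, it has mean $g(v_i)$. Azuma's inequality, applied in both directions of time, shows that w.o.p.
$$\sum_{i=1}^h g(v_i)\le\frac1{r-1}\sum_{i=0}^{h-1}(1-g(v_i))+\frac{\zeta h}{2r}.$$
This gives $\sum_{i<h}1/d(v_i)\le(1+\zeta)h/d$. That sum is always at most $rh/d$, so conditioning on $v_0$ proves (2). ∎

## 3. Planting a tree in a binomial set

Let $C$ be a random copy of a planted tree $B$ with the root at a fixed vertex $u$. We also write $C$ for its support, and $C_1$ for the support of its first step. Call $C$ *diffuse* if:

- $r|B|\le k^a$; and
- its law is at most twice the law of a process that maps the edges in turn, parents first, and, given the past, uses any prescribed edge with probability at most $k^{a-1}$.

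The dominating process may stop early and need not produce a copy.

**Lemma 5.** *Let $C$ be diffuse. Let $(W_y)_{y\in U}$ be independent, with mean $1$ and values in $[0,k^a]$. Put $W(D)=\prod_{y\in D}W_y$ and*
$$L=\mathbb E_C\,W(C),\qquad L_x=\mathbb E_C[1_{x\in C}W(C-x)].$$
*With probability at least $1-\exp(-k^{2a})$, we have $|L-1|\le k^{-a}$ and, for all $x$,*
$$L_x\le\mathbb P(x\in C\setminus C_1)+\mathbb E_C[1_{x\in C_1}W(C_1-x)]+k^{-1-a}.$$

*Proof.* Put $b=k^{a-1}$, $j=|B|$ and $\sigma=k^{-1/(3r)}$. For $|D|=t\ge1$ and $x\notin D$, we claim that $\mathbb P(D\subseteq C)\le\sigma^t$ and
$$\mathbb P(x\in C\setminus C_1,\ D\subseteq C)\le\frac{\sigma^t}k,\qquad \mathbb P(x\in C_1,\ D\subseteq C\setminus C_1)\le\frac{\sigma^t}k. \tag{3}$$

Assign each specified element to the step whose support is to contain it. In the dominating process, an assignment using $i$ steps succeeds with probability at most $b^i$. Thus $\mathbb P(D\subseteq C)\le2j^tb^{t/r}\le\sigma^t$.

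In (3), an assignment using $i\ge2$ steps has $i\ge\max(2,(t+1)/r)\ge1+t/(2r)$. An assignment using one step has $t<r$ and cannot use the first step. In this case the specified elements determine the edge, and the parent step must pick one of its $r$ vertices, so the probability is at most $rb^2$. Both probabilities in (3) are therefore at most $2rj^{t+1}b^{1+t/(2r)}\le\sigma^t/k$.

We use Bonami's hypercontractive inequality [12, Chapter 9] in the following form. If the $\chi_y$ are independent with mean zero, $|\chi_y|\le M$ and $s\ge2$, then
$$\Big\|\sum_D\alpha_D\prod_{y\in D}\chi_y\Big\|_s^2\le\sum_D\alpha_D^2(sM^2)^{|D|}.$$
This follows from the case of uniform signs by Jensen's inequality, since $\chi_y/M$ is a conditional expectation of a uniform sign.

Let $A$ be an event determined by $C$, and let $C'\subseteq C$. Suppose that $\alpha_D:=\mathbb P(A,\ D\subseteq C')\le\tau\sigma^{|D|}$ for all nonempty $D$. Then
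$$Z:=\mathbb E_C[1_AW(C')]=\sum_D\alpha_D\prod_{y\in D}(W_y-1).$$
Taking $s=k^{3a}$, we obtain
$$\|Z-\mathbb P(A)\|_s^2\le\tau\,\mathbb P(A)\big((1+\sigma k^{5a})^{k^a}-1\big)\le2\tau\,\mathbb P(A)\,\sigma k^{6a}. \tag{4}$$
With $\tau=1$, Markov's inequality gives $\mathbb P(|L-1|>k^{-a})\le e^{-s}$.

By (3), we may apply (4) with $\tau=1/k$ to
$$Z_x=\mathbb E_C[1_{x\in C\setminus C_1}W(C-x)],\qquad Z'_x=\mathbb E_C[1_{x\in C_1}W(C\setminus C_1)].$$
Each deviates from its mean by more than $k^{-1-(r+1)a}$ with probability at most $z_x^{s/2}$, where $z_x=2\sigma k^{1+(2r+8)a}\,\mathbb P(x\in C)$. Since $\mathbb P(x\in C)\le2k^{2a-1}$, we have $\max_x z_x=o(1)$. Also $\sum_xz_x\le k^2$. So these probabilities sum to at most $2k^2e^{-s}$.

Finally, the event $x\in C_1$ determines $C_1$. Hence $L_x=Z_x+W(C_1-x)Z'_x$, where $W(C_1-x)\le k^{(r-1)a}$. The lemma follows. ∎

Let $S_q$ be a *$q$-random* subset of $U$, containing each element independently with probability $q$. For random sets, write $A\preceq A'$ if they can be coupled so that $A\subseteq A'$ except with probability $\exp(-k^a)$. By Strassen's theorem (max-flow min-cut), this holds if $\mathbb EF(A)\le\mathbb EF(A')+\exp(-k^a)$ for every increasing $F:2^U\to\{0,1\}$.

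The *load* of a random set is $\lambda(C)=\max_x\mathbb P(x\in C)$. Given a parameter $\theta\in[k^{-a},1/2]$, define
$$\operatorname{cost}(C)=(1+3k^{-a})\big(\lambda(C)+\theta^{-r}\lambda(C_1)+1/k\big).$$

**Lemma 6.** *Let $C$ be diffuse, with $\operatorname{cost}(C)\le p<1$, and let $0<q<1$. The binomial sets below are independent of $C$.*

*(a) If $q':=q-(1-q)p\ge\theta$, then $C\cup S_{q'}\preceq S_q$.*

*(b) If $q\le1-\theta$, then $S_{q-qp}\preceq S_q\setminus C$.*

*Proof.* (a) For $t\in[0,1]$, define $Y_t$ as follows. Given $C$, include elements independently, with probability $q+t(1-q)$ inside $C$ and $q_t=q-t(1-q)p$ outside $C$. Then $Y_0\sim S_q$ and $Y_1\sim C\cup S_{q'}$.

Let $S$ be $q_t$-random. Let $W_y$ be the likelihood ratio of Bernoulli$(q+t(1-q))$ to Bernoulli$(q_t)$, evaluated at $1_{y\in S}$. It has mean $1$ and is at most $1/\theta$. For increasing $F$, put $\partial_xF(S)=F(S\cup\{x\})-F(S\setminus\{x\})\ge0$. This does not depend on whether $x\in S$. Differentiating and changing measure gives
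$$\frac{d}{dt}\mathbb EF(Y_t)=(1-q)\,\mathbb E_S\sum_x\partial_xF(S)\,\big[L_x-p(L-W_xL_x)\big],$$
where $L-W_xL_x=\mathbb E_C[1_{x\notin C}W(C)]\ge0$.

On the event of Lemma 5 we have
$$L_x\le\lambda(C)+\theta^{-r}\lambda(C_1)+1/k\le k^{-2a}.$$
Hence $L-W_xL_x\ge1-2k^{-a}$, and every bracket is nonpositive. Off that event, the sum is at most $\sum_xL_x\le k^ak^{ak^a}$. So the derivative is at most $\exp(-k^a)$, which proves (a).

(b) Apply (a) with $\tilde q=1-q+qp$, for which $\tilde q-(1-\tilde q)p\ge1-q\ge\theta$. This gives $C\cup S_{1-q}\preceq S_{\tilde q}$. Now take complements. ∎

## 4. Embedding from a random stock

A *state* is a pair $(X,S)$. Here $X$ is a random copy of a tree, possibly empty, called the *visible part*. The *stock* $S$ is $q$-random and independent of $X$. The density $q$ is deterministic and will always lie in $[\theta,1-\theta]$. The *available set* is $S$ minus the vertices and colours of $X$.

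A *block* is a random copy $C$ of a planted tree, with a prescribed conditional law $\mu$ given $X$, whose support avoids the vertices and colours of $X$. It has *price $p$* if, w.o.p. over $X$, the law $\mu$ is diffuse with cost at most $p$. We use three operations. Each depends only on the state and on fresh randomness.

- **Extend.** Put $q'=q-(1-q)p$. Given $X$, use Lemma 6(a) to draw $Y\subseteq S$ with the law of $C\cup S'$, where $C\sim\mu$ and $S'\sim S_{q'}$ are independent. Draw the steps of $C$ one by one, and then $S'$, from their conditional law given $Y$. The new state is $((X,C),S')$.
- **Forget.** From a state $((X,C),S)$, use Lemma 6(b), given $X$, to draw a $(q-qp)$-random set $S'\subseteq S\setminus C$. The new state is $(X,S')$. The block $C$ stays in the embedding but is no longer visible.
- **Split.** Partition $S$ randomly into stocks of prescribed densities with sum $q$. Each forms a state with $X$, and may be discarded.

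For the exceptional values of $X$ we use independent couplings. Thus *all the stated laws are exact, and only the inclusions can fail*, each with negligible probability. If none fails, available sets only shrink, and each new block is taken from an available set and removed from it. The new blocks then have pairwise disjoint supports, which avoid the initial visible part.

We will use the following accounting rule.

> **(∗)** If we extend by blocks of prices $p_1,\dots,p_j$ and then forget blocks of the same prices, the density falls by at most $\sum p_i$.

Indeed, let $q^*$ be the density between the two phases. The extensions lose at most $(1-q^*)\sum p_i$, and forgetting loses at most $q^*\sum p_i$.

**Lemma 7.** *Suppose the block is a path, and that under $\mu$ each step, given the earlier steps, uses any prescribed edge with probability at most $k^{a-1}$. Then w.o.p. every step taken by Extend had, given the entire history, probability at most $(1+3k^{-a})q'^{-r}$ times its conditional probability under $\mu$.*

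*For a one-edge block, this bound holds for all possible steps outside an event of probability at most $\exp(-k^{2a})$ determined by $(X,Y)$.*

*Proof.* Put $W_y=1_{y\in Y}/q'$. Given $X$ and $Y$, the law of $C$ is proportional to $\mu(C)W(C)$. Let $L^{(i)}$ be the $\mu$-expectation, given the first $i$ steps, of the product of $W$ over the supports of the later steps. The ratio at step $i$ is at most $q'^{-r}L^{(i)}/L^{(i-1)}$.

The remaining path is diffuse or empty. So if $Y$ were $q'$-random and independent of $C$, Lemma 5 would give $|L^{(i)}-1|\le k^{-a}$ except with probability $\exp(-k^{2a})$. The true joint law has density $W(C)\le k^{ak^a}$ relative to that law, which proves the first claim.

For a one-edge block, $L^{(1)}=1$ and the bad event is $L^{(0)}<1-k^{-a}$. The density of $Y$ relative to $S_{q'}$ is $L^{(0)}$, which is below $1$ on this event. So Lemma 5 gives the second claim. ∎

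Suppose now that the visible part is the image of one *current edge* $f$ and is a uniform arc. A *branch at $f$* is a tree $f\cup T_{f'}$, rooted at $f$, where $f'$ is a child of $f$. We combine the operations into two moves.

- **Excursion.** Take a distribution on copies of a branch at $f$, with uniform root arc, and divide its other edges into successive blocks. Extend by these blocks in order, then forget them in reverse order. The current edge is still $f$.
- **Advance.** Take a distribution on copies of a descending path $f=f_0,f_1,\dots,f_j$, with uniform root arc. Extend by the block $f_1,\dots,f_j$. Then forget the reversed block $f_{j-1},\dots,f_0$, whose law is taken conditionally on the image of $f_j$. The current edge becomes $f_j$.

For a one-edge advance we always use a uniform step along an edge other than the current one. This law is symmetric, so the new arc is exactly uniform.

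For longer advances the new arc will be *nearly uniform*, that is, at negligible total variation distance from uniform. The stock is exactly independent of this arc. Treating the arc as uniform therefore changes later probabilities negligibly, and these errors add over the at most $k$ advances.

In the rest of this section and in Section 5, the host $G$ has minimum degree at least $k/K$, where $K$ is fixed. An *$\eta$-sampler* for a rooted tree is a random copy of it, revealed in a fixed depth-first order, such that:

- the root arc is uniform, and the image of every edge is nearly uniform;
- given the earlier steps, every possible step has at most $1+\eta$ times its probability under the walk.

**Lemma 8.** *If $k^{-a/2}\le\eta\le(\log k)^{-2}$, every rooted tree with at most $\eta^{2r+4}k$ edges has an $\eta$-sampler.*

*Proof.* Put $\theta=\eta^2$. We show by induction on $j\le1+\log_2k$ that such a tree with fewer than $2^j$ non-root edges has a sampler with ratio $(1+(2r+4)\theta)^j$ and total variation errors at most $3jk\exp(-k^a)$. This ratio is at most $1+\eta$. The case $j=0$ is trivial.

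Form a spine by starting at the root and always moving to a child $f$ with $|T_f|$ largest. Each branch leaving the spine has fewer than $2^{j-1}$ non-root edges, so it has a sampler by induction. Start with a uniform arc and an independent stock of density $1-\theta$. At each spine edge, make an excursion into each such branch using its sampler, and then advance one edge.

Let all blocks be single edges. Each has price $O(\theta^{-r}/k)$, with no exceptional values of $X$. There are at most $\theta^{r+2}k$ blocks, so by (∗) the density stays above $1-2\theta$. By Lemma 7, the step probabilities obey the claimed bound.

With probability at most $3k\exp(-k^a)$, an inclusion fails or the exceptional event of Lemma 7 occurs. Either is detected before the next step is drawn. From that moment, choose each remaining step uniformly among those whose support avoids everything used. Such steps have ratio $1+O(\theta^{r+2})$.

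The result is always a copy, and the errors in the marginals increase by at most $3k\exp(-k^a)$. The ratio bound holds given the entire history, and hence given the earlier steps. ∎

## 5. Trees with few leaves

**Proposition 9.** *There is $c=c(r)\in(0,a/7)$ such that the following holds for fixed $K$ and large $k$, with $\zeta=k^{-c}$ and $h=\lceil k^{3c}\rceil$. Let $G$ have minimum degree at least $k/K$, and let $p\le K/k$. Suppose that $\pi$-almost every $u$ satisfies*
$$\max_x\ \mathbb P(\text{the walk of }P_h\text{ from }u\text{ is a copy whose support contains }x)\le hp. \tag{5}$$
*Let $T$ be a rooted tree with $m\le k$ edges and at most $k^{1-a/2}$ leaves, where $mp\le1-\sqrt\zeta$. Then there is a random map $\phi$ from $T$ to $G$, revealed edge by edge with parents first, such that:*

*(i) w.o.p. $\phi$ is a copy;*

*(ii) the image of every edge is nearly uniform;*

*(iii) if $g\in[0,1]$ is a function of one non-root step and the images of the earlier edges, and $g'$ is obtained by replacing that step with a uniform step at the same vertex, then $\mathbb Eg\le k^a\,\mathbb Eg'$ up to a negligible additive error.*

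*Proof.* Put
$$\eta=\zeta/h,\qquad s=\eta^{2r+4},\qquad\theta=\zeta s,\qquad\ell=h\lceil\theta^{-r-1}\rceil,\qquad\eta'=\zeta/\ell .$$
Since $1/\eta'=k^{O_r(c)}$, we can choose $c$ so that $\eta'^{-(2r+5)}\le k^{a/2}$. In particular $\theta^{-r}\le\zeta\ell$ and $\ell^2\le k^{a/2}$.

The *spine* consists of the root and all edges $f$ with $|T_f|\ge sk/2$. It has at most $2/s$ leaves. By Lemma 8, each branch leaving the spine has an $\eta$-sampler, and the path with $\ell+1$ edges has an $\eta'$-sampler.

Partition the non-root edges into $O(k^{1-a/2})$ descending paths, each inside the spine or inside one branch, in which every edge but the last has exactly one child in $T$. Cut each path into *long blocks* of $\ell$ edges and fewer than $\ell$ one-edge blocks. The edges of a block are consecutive in any depth-first order.

Map the root to a uniform arc. At the current spine edge, make an excursion into each branch leaving the spine, using its $\eta$-sampler. Then split the stock among the spine children. For each of these in turn, advance through the next block and continue recursively. Long advances use the $\eta'$-sampler.

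*One-edge blocks.* Each has price $O(\theta^{-r}/k)$. Their total price is $O(\ell\theta^{-r}k^{-a/2})=O(\zeta)$.

*Long blocks in the forward direction.* Cut the block into $\ell/h$ segments of $h$ edges. Given the earlier steps, a segment is a copy whose law is at most $(1+\eta)^h\le1+2\zeta$ times that of the walk. Since the sampler's marginals are nearly uniform, w.o.p. every segment starts at a vertex satisfying (5). So, w.o.p. over the visible part, the block has load at most $(1+2\zeta)\ell p$ plus a negligible term.

*The reversed block of a long advance.* The law of the whole path is at most $(1+\eta')^\ell\le1+2\zeta$ times that of the stationary walk. Its last arc is nearly uniform, so w.o.p. that arc has at least $1-\zeta$ times the uniform probability. Given such an arc, reversibility shows that the reversed block has law at most $1+4\zeta$ times that of the walk. It is therefore diffuse. By the same division into segments, w.o.p. its load is at most $(1+4\zeta)\ell p$ plus a negligible term.

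In both directions the first step has load $O(1/k)$. Hence long blocks have price $\ell p+O(\zeta\ell/k)$, and the total price is at most $mp+O(\zeta)$.

Give each stock a density equal to the total price of the blocks it must supply, plus $\theta$ for each leaf of the spine that it serves. The initial density is at most $mp+O(\zeta)+2\theta/s\le1-\theta$. By (∗), all densities remain in $[\theta,1-\theta]$.

This proves (i) and (ii). By Lemma 7, w.o.p. every step taken had conditional probability at most $4\theta^{-r}\le k^a$ times its probability under the walk. This gives (iii). ∎

**Proof of Theorem 2.** Take $c_r=c/3$. Pass to a subhypergraph of maximum average degree $d\ge(1+\zeta^{1/3})k$. By Lemma 4 and (1), condition (5) holds with $K=r$ and $p=(1+2\zeta)/d$. Since $kp\le1-\sqrt\zeta$, Proposition 9 applies to $P_k$. ∎

## 6. General trees

We embed a subtree with few leaves in one random part of $U$, and the small pendant trees in other parts. We first describe walks inside a random part.

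Let $H$ have minimum degree at least $k/r$. Let $R$ be $\rho$-random, with $\rho>0$ fixed, and put $W_y=1_{y\in R}/\rho$. The *$R$-walk* chooses each step uniformly among those with support in $R$, and stops if there is none. A vertex $v$ is *regular* if it lies in $(1\pm k^{-1/3})\rho^rd(v)$ edges $e$ with $\bar e-v\subseteq R$. An outcome is *good* if it is a copy and all its vertices are regular.

Define $\xi_v\in\mathbb R^U$ by
$$\xi_v(x)=\frac{W(\bar e-v-x)-1}{d(v)}\quad\text{if }v\in e\text{ and }x\in\bar e-v,$$
and $\xi_v(x)=0$ if there is no such edge $e$. We always have $\|\xi_v\|_\infty=O(1/k)$ and $\|\xi_v\|_2^2=O(1/k)$.

**Lemma 10.** *Fix a vertex $u$ and a planted tree $B$ with $|B|\le k^{a/2}$. W.o.p. over $R$ the following hold.*

*(a) The $R$-walk of $B$ from $u$ is good with probability $1-o(1)$. In particular, $u$ is regular.*

*(b) For every $x$, the probability that it is good and has $x$ in its support is at most $\rho^{-1}(w_B(u)+\xi_u(x))+o(1/k)$.*

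*(c) If $v$ is a uniform neighbour of $u$ in $H$, then $\mathbb E_v|\langle\xi_v,y\rangle|=O(k^{-2/3})\|y\|_2$ for all $y\in\mathbb R^U$.*

*Proof.* (a) By Chernoff's inequality, a fixed vertex is irregular with probability $\exp(-\Omega(k^{1/3}))$. Up to its first irregular vertex, the $R$-walk has density at most $(2\rho^{-r})^{|B|}$ relative to the ordinary walk. So, averaged over $R$, it meets an irregular vertex with negligible probability. While it stays at regular vertices, it repeats a vertex or colour with probability $O(|B|^2/k)$.

(b) Let $C$ be the ordinary walk conditioned on being a copy, and let $\mu$ be its law. The conditioning event has probability $1-O(|B|^2/k)$, even given the first step. So $C$ is diffuse and $\mathbb P(x\in C)\le w_B(u)+o(1/k)$. Also $\mathbb P(x\in C_1)=1/d(u)+o(1/k)$ whenever $x$ is in the support of a step at $u$. Lemma 5 gives, for all $x$,
$$L_x\le w_B(u)+\xi_u(x)+o(1/k)=O(|B|/k).$$
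Under the $R$-walk, a good outcome $C$ has probability at most $(1+O(|B|k^{-1/3}))\mu(C)W(C)$. Summing over the outcomes that contain $x$ proves (b).

(c) Fix $v\ne v'$. Then $d(v)d(v')\langle\xi_v,\xi_{v'}\rangle$ is a sum of $O(d(v))$ bounded terms indexed by $x$. Each term depends on $O(1)$ variables $W_y$, and each variable affects $O(1)$ terms. A term involves edges $e\ni v$ and $e'\ni v'$. If $e\ne e'$, then $\bar e\cap\bar e'=\{x\}$, so the term has mean zero. Only $O(1)$ terms have $e=e'$.

By McDiarmid's inequality, w.o.p. the sum is $O(d(v)^{2/3})$, and hence $|\langle\xi_v,\xi_{v'}\rangle|=O(k^{-4/3})$. Independent uniform neighbours $v,v'$ of $u$ coincide with probability $O(1/k)$. So w.o.p. $\mathbb E_{v,v'}|\langle\xi_v,\xi_{v'}\rangle|=O(k^{-4/3})$. For suitable signs $s_v$,
$$\mathbb E_v|\langle\xi_v,y\rangle|=\langle\mathbb E_vs_v\xi_v,y\rangle\le\|y\|_2\big(\mathbb E_{v,v'}|\langle\xi_v,\xi_{v'}\rangle|\big)^{1/2},$$
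which proves (c). ∎

We also need Kahn's form of the Frankl–Rödl–Pippenger theorem.

**Theorem (Kahn [8]).** *For all $j$ and $\beta>0$ there is $\beta'>0$ with the following property. Suppose a hypergraph with edges of size at most $j$ has nonnegative edge weights. Suppose the total weight on each vertex is at most $1$, and on each pair of vertices at most $\beta'$. Then it has a matching of size at least $1-\beta$ times the sum of all the weights.*

**Proof of Theorem 1.** Choose constants $\delta\ll1/M\ll\gamma=1/N\ll\varepsilon$, with $M$ and $N$ integers. Since $k\ge1/\delta$, by decreasing $\delta$ at the end we may assume that $k$ is large in terms of these constants. Constants in $O(\cdot)$ depend only on $r$ and $\gamma$.

Pass to a subhypergraph $H$ of maximum average degree $d$. Then $k/d\le1-10\gamma$, and $H$ has minimum degree at least $k/r$.

Root $T$ at any edge. The *core* $T_0$ consists of the edges $f$ with $|T_f|>k^{a/2}$. Put $m=|T_0|$. The core has at most $k^{1-a/2}$ leaves. The *pieces* are the planted trees $T_f$ for which $f\notin T_0$ and the parent of $f$ is in $T_0$. A piece is *tiny* if it has at most $M$ edges.

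**Step 1: partitioning $U$.** Label the elements of $U$ independently and uniformly from $[N]$. For nonempty $I\subseteq[N]$, let $R_I$ be the set of elements with label in $I$; its density is $|I|/N$. Take $c,\zeta,h$ from Proposition 9. Call $u$ *typical* if it satisfies (2), and satisfies the conclusions of Lemma 10 for every $R_I$ and every $B$ that is a piece or $P_h$.

Fix $I_0$ of density $\alpha\in[m/d+\gamma,\,m/d+2\gamma]$. Let $G_0$ consist of the edges $e$ with $\bar e\subseteq R_{I_0}$. The walk in $G_0$ is the $R_{I_0}$-walk.

Choose a uniform arc $e$ of $H$, and condition the labels on $\bar e\subseteq R_{I_0}$. The first vertex of $e$ has law $\pi_H$, and given the labels it has law $\pi_{G_0}$. The conditioning multiplies probabilities by at most $\alpha^{-r-1}$, so w.o.p. this vertex is typical. By (1) and Markov's inequality, we can fix labels such that $\pi_{G_0}$-almost every vertex is typical and
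$$\sum_{\text{pieces }B}\mathbb E_{\pi_{G_0}}w_B\le(k-m)/d+\gamma. \tag{6}$$
Here and below, $w_B$ and $\xi_v$ are computed in $H$.

Typical vertices of $G_0$ have degree at least $2rd_0$, where $d_0=\gamma^rk/(4r^2)$. Repeatedly delete vertices of degree less than $d_0$, and call the result $G$. Suppose $D$ edges are deleted. The $G_0$-degrees of the deleted vertices sum to at most $rD$, so
$$D\le\sum_{v\text{ atypical}}d_{G_0}(v)+D/2 .$$
Thus only a negligible fraction of the edges is deleted, and $\pi_G$ is negligibly close to $\pi_{G_0}$. Moreover, $\pi_G$-almost every $u$ is typical and has $d_G(u)=\Omega(d_H(u))$.

**Step 2: the core.** By stationarity, from almost every vertex the $G_0$-walk of $P_h$ w.o.p. meets no deleted edge and no irregular vertex. The $G$-walk can be coupled to agree with it until it uses a deleted edge. By (2) and Lemma 10(b), $G$ therefore satisfies (5) with $p=1/(\alpha d)+o(1/k)$. Since $mp\le1-\gamma+o(1)$, Proposition 9 gives a random map $\phi$ from $T_0$ to $G$.

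Let $u_B$ be the image of the root vertex of the piece $B$. Fix $I$, and consider the vectors $\xi_v$ for $R=R_I$. Suppose the root of $B$ first appears in a later edge than the root of $B'$. By Proposition 9(ii), w.o.p. that later step is taken at a typical vertex $u$ with $d_G(u)=\Omega(d_H(u))$. Proposition 9(iii) and Lemma 10(c) then give
$$\mathbb E|\langle\xi_{u_B},\xi_{u_{B'}}\rangle|=O(k^{a-2/3-1/2})=o(1/k).$$
Since $\Delta(T)\le\delta k$, at most $r\delta k^2$ ordered pairs of pieces have roots that first appear in the same edge. Each such pair contributes $O(1/k)$. Hence $\xi^I:=\sum_{B\text{ tiny}}\xi_{u_B}$ satisfies $\mathbb E\|\xi^I\|_2^2=O(\delta k)$.

Let $Z_1$ be the sum of $w_B(u_B)$ over the tiny pieces, and $Z_2$ the sum over the other pieces. By (6), Proposition 9 and Markov's inequality, we can fix a copy $\phi$ of $T_0$ such that all its vertices are typical and
$$Z_1+Z_2\le(k-m)/d+2\gamma,\qquad\|\xi^I\|_2^2=O(\delta k)\ \text{ for all }I .$$
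Choose disjoint $I_1,I_2\subseteq[N]\setminus I_0$ of densities $\rho_i\in[Z_i+2\gamma,\,Z_i+3\gamma]$. This is possible because $k/d+10\gamma\le1$.

**Step 3: most tiny pieces.** Form an auxiliary hypergraph whose vertices are the tiny pieces and the elements of $R_{I_1}$. Give the edge $\{B\}\cup C$ weight equal to the probability that the $R_{I_1}$-walk of $B$ from $u_B$ is good with support $C$. The weight on each $B$ lies between $1-o(1)$ and $1$.

By Lemma 10(b), the weight on an element $x$ is at most
$$\rho_1^{-1}\big(Z_1+\xi^{I_1}(x)\big)+o(1).$$
This is always $O(1)$, and it is at most $1$ unless $\xi^{I_1}(x)>\gamma$. There are only $O(\delta k)$ elements with $\xi^{I_1}(x)>\gamma$. Delete them, losing total weight $O(\delta k)$.

A pair $\{B,x\}$ has weight $O(M/k)$. Now consider two elements $x,y$. They can both lie in the first step of $B$ only if $u_B$ belongs to the unique edge $e$ with $x,y\in\bar e$. This concerns at most $r\delta k$ pieces, each contributing $O(1/k)$. All other placements of $x,y$ have probability $O(M^2/k^2)$ per piece, as in the proof of (3). So every pair has weight $O(\delta)$.

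By Kahn's theorem, all but $k/M^2$ of the tiny pieces have copies with pairwise disjoint supports in $R_{I_1}$.

**Step 4: the remaining pieces.** At most $2k/M$ pieces remain, and their values $w_B(u_B)$ sum to at most $Z_2+r/M$. For each of them, let $C_B$ be the $R_{I_2}$-walk from $u_B$ conditioned on being good. By Lemma 10, $C_B$ is diffuse, its first step has load $O(1/k)$, and
$$\lambda(C_B)\le(1+o(1))\,w_B(u_B)/\rho_2+O(1/k).$$
With $\theta=\gamma/2$, the costs sum to at most $Z_2/\rho_2+O(1/M)+o(1)\le1-\gamma$.

Start with an empty visible part and a fresh stock of density $1-\theta$. For each remaining piece in turn, extend by $C_B$ and then forget it. By (∗) the density stays at least $\theta$, so w.o.p. the supports are pairwise disjoint.

The core, the supports from Step 3 and the supports from Step 4 lie in the disjoint sets $R_{I_0}$, $R_{I_1}$ and $R_{I_2}$. Together they give a rainbow copy of $T$. ∎

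## 7. Proof of Proposition 3

Let $q\equiv1\pmod{r(r-1)}$ be a large prime, and put $n=q^2$ and $s=r-1\ge3$. On each line of the affine plane of order $q$, independently place a uniformly relabelled copy of a fixed $S(2,r,q)$. The union is a linear $r$-graph that is regular of degree $d=(n-1)/s$.

Let $T$ consist of one edge together with $\lceil(1-\varepsilon)d/2\rceil$ pendant edges at each of two of its vertices. Then $d\ge(1+\varepsilon)|T|$ for large $q$. We show that, for small $\varepsilon$, with high probability there is no copy of $T$.

Fix the two centres $u,v$ and delete the line $uv$. The other lines through $u$ partition the remaining points into $q$ *rows* of size $q-1$. The lines through $v$ likewise give $q$ *columns*. The edges at $u$ partition each row into $s$-sets, and the edges at $v$ do the same for each column. These $2q$ partitions are independent and uniform.

A copy of $T$ gives disjoint sets $A,A'$, each of size at least $(1/2-\varepsilon)n$, where $A$ is a union of row parts and $A'$ is a union of column parts. Put
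$$E=\sum_{\text{rows }J}\log_2\binom{q-1}{|A\cap J|},\qquad E'=\sum_{\text{columns }J}\log_2\binom{q-1}{|A'\cap J|}.$$
A given $t$-subset of a row can be a union of parts only if $s\mid t$, and then this has probability
$$\binom{(q-1)/s}{t/s}\Big/\binom{q-1}t\le\binom{q-1}t^{-2/3}.$$
So a given pair $(A,A')$ occurs with probability at most $2^{-2(E+E')/3}$.

We claim that $E+E'>n/10$. Let $\hat A$ be the union of the rows in which $A$ has a majority, and define $\hat A'$ similarly using columns. Since $\binom bt\ge2^{\min(t,b-t)}$, we have $|A\triangle\hat A|\le E$ and $|A'\triangle\hat A'|\le E'$. If $E+E'\le n/10$, then $\hat A$ contains at least $q/3$ rows and $\hat A'$ at least $q/3$ columns. Every row meets all but one column, so $|\hat A\cap\hat A'|>n/10\ge E+E'$. This contradicts $A\cap A'=\emptyset$.

There are $2^{o(n)}$ choices for $u$, $v$ and all the intersection sizes. Given these, a pair $(A,A')$ is determined by one of its members and the at most $2\varepsilon n$ uncovered points. So there are at most $2^{\min(E,E')+H_2(2\varepsilon)n}$ pairs, where $H_2$ is binary entropy. The probability that $T$ occurs is therefore at most $2^{(H_2(2\varepsilon)-1/60+o(1))n}$, which tends to zero for small $\varepsilon$. ∎

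## References

1. R. Adak, P. Verma, Linear Turán numbers of uniform hypertrees, arXiv:2607.16854.
2. C. Bowtell, R. Montgomery, A. Müyesser, A. Pokrovskiy, A proof of Andersen's rainbow path conjecture for large $n$, arXiv:2608.06369.
3. M. Bucić, B. Frederickson, A. Müyesser, A. Pokrovskiy, L. Yepremyan, Towards Graham's rearrangement conjecture via rainbow paths, preprint, 2025.
4. B. Ergemlidze, E. Győri, A. Methuku, On the rainbow Turán number of paths, *Electron. J. Combin.* 26 (2019).
5. A. Gyárfás, M. Ruszinkó, G. N. Sárközy, Linear Turán numbers of acyclic triple systems, *European J. Combin.* 99 (2022), 103435.
6. E. Győri, N. Salia, Linear three-uniform hypergraphs with no Berge path of given length, *J. Combin. Theory Ser. B* 171 (2025), 36–48.
7. S. Im, J. Kim, J. Lee, A. Methuku, A proof of the Elliott–Rödl conjecture on hypertrees in Steiner triple systems, arXiv:2208.10370.
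8. J. Kahn, A linear programming perspective on the Frankl–Rödl–Pippenger theorem, *Random Structures Algorithms* 8 (1996), 149–157.
9. P. Keevash, D. Mubayi, B. Sudakov, J. Verstraëte, Rainbow Turán problems, *Combin. Probab. Comput.* 16 (2007), 109–126.
10. R. Montgomery, A. Pokrovskiy, B. Sudakov, Embedding rainbow trees with applications to graph labelling and decomposition, *J. Eur. Math. Soc.* 22 (2020).
11. E. Mossel, J. Niles-Weed, N. Sun, I. Zadik, A second moment proof of the spread lemma, preprint, 2022.
12. R. O'Donnell, *Analysis of Boolean Functions*, Cambridge University Press, 2014.
13. M. Ramani, Linear Turán numbers of four-edge uniform paths via incidence rank, arXiv:2609.20173.
14. O. Riordan, A. Scott, A short proof of the Erdős–Sós conjecture, arXiv:2609.15893.
15. C. Tang, H. Wu, J. Zhang, The linear Turán number of the 3-graph $P_5$, arXiv:2601.19068.
16. R. M. Wilson, An existence theory for pairwise balanced designs III, *J. Combin. Theory Ser. A* 18 (1975), 71–79.
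17. J. Zhou, X. Yuan, Turán problems for star-path forests in hypergraphs, arXiv:2403.06637.
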